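# Closed barriers in simple manifolds: non-injective weighted ray transforms and minimal hyperspheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$ we construct a simple Riemannian manifold and a smooth positive weight for which the weighted geodesic ray transform is not injective. This answers an open question in integral geometry. We also construct, in every dimension $n\geq 3$, a simple manifold containing a closed stable minimal hypersurface. Thus simple manifolds need not satisfy White's isoperimetric inequality for hypersurfaces.

## 1. Introduction

A compact connected Riemannian manifold $(M^n,g)$ is *simple* if it has strictly convex boundary, no trapped geodesics and no conjugate points. For $v\in SM$, let $\gamma_v$ be the maximal geodesic with initial velocity $v$. Given a weight $w\in C^\infty(SM)$, set
$$I_wf(v)=\int w(\dot\gamma_v(t))\,f(\gamma_v(t))\,dt .$$

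**Problem.** If $M$ is simple and $n\ge 3$, is $I_w$ injective for every smooth nowhere vanishing weight?

The problem is recorded as open in [R, §3.4].

### Previous results

* For $n=2$ the answer is no, already on the Euclidean disc (Boman [B]).
* For $n\ge3$ the answer is yes if $M$ admits a strictly convex function (Uhlmann–Vasy [UV]; Paternain–Salo–Uhlmann–Zhou [PSUZ]).
* On a simple manifold the kernel is finite-dimensional. It is trivial if both the metric and the weight are analytic (Frigyik–Stefanov–Uhlmann [FSU]).
* For $n\ge3$ there are counterexamples with weights of low regularity (Goncharov–Novikov [GN]).

It was recently shown that simple manifolds need not admit strictly convex functions. Lam [L] found a minimal $\mathbb{RP}^2$ in a simple five-dimensional ball. Amar [A] found, for all $n\ge 3$, a simple ball containing a hypersphere with a concave direction at each point, and indicates how to obtain $n-2$ such directions. Both papers report constructions with geodesic nets by Jia and by Petrunin–Korshunov.

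These examples obstruct the known method of proving injectivity, but do not decide the Problem. To my knowledge, no closed minimal *hypersurface* in a simple manifold was known either.

### New results

**Theorem A.** For each $n\ge3$ there is a nonempty $C^\infty$-open set of simple metrics on the closed $n$-ball $M$ with the following property. For every $N$ there is a smooth weight $w>0$, with $w(-v)=w(v)$, such that $\ker I_w$ contains $N$ linearly independent functions in $C_c^\infty(\operatorname{int}M)$.

**Theorem B.** For each $n\ge3$ there is a simple metric on the closed $n$-ball whose interior contains an embedded, strictly stable, minimal $(n-1)$-sphere.

Theorem B lowers the codimension in Lam's theorem from three to one. It also lowers the ambient dimension from five to three, which is optimal because simple surfaces have no closed geodesics.

White [W, Theorem 2.1] proved that a compact mean convex manifold with boundary, of dimension at most $7$, satisfies
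$$|S|\le C\Big(|\partial S|+\int_S|H|\Big)$$
for all hypersurfaces $S$ exactly when it contains no closed embedded minimal hypersurface. By Theorem B, simplicity does not imply this inequality.

Theorem A rests on a general criterion. Call a nonempty open set $U$ with $\overline U\subset\operatorname{int}M$ a **barrier** if, for each $p\in\partial U$, some covector at $p$ is nonzero on every $v\in S_pM$ for which $\gamma_v$ misses $U$.

**Theorem C.** Let $M$ be compact, connected and nontrapping, with strictly convex boundary. Let $U$ be a barrier and $O\subset \operatorname{int}M$ an open neighbourhood of $\partial U$. Then there are a nonzero $f\in C_c^\infty(O)$ and a smooth even weight $w>0$, equal to $1$ over $M\setminus\operatorname{supp}f$, such that $I_wf=0$.

These results do not decide Michel's conjecture, or injectivity for attenuations depending only on position.

### Method and credit

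Our argument has parallels with White's paper [W], which motivates Theorem B. He traces the failure of an analytic estimate to a closed geometric obstruction. To do so he normalises a sequence of counterexamples and passes to a weak limit in which the error terms vanish.

Here barriers are the closed obstruction. A normalisation and compactness argument proves that our metrics are simple: normalised Jacobi fields converge to a limit that cannot exist (§4). What disappears in our weak limits is the symmetric derivative of a small vector field. This is the kind of tensor that White's stationary varifolds annihilate.

Several ideas are borrowed.

* The oscillating layers and the correction formula in §2 extend Boman's construction [B].
* Placing an oscillating symmetric derivative in a thin shell, and treating steep and grazing geodesics separately, appear in [A].
* Shielding by strong negative curvature goes back to Gulliver [G].
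* Lemma 3 is an explicit instance of Gromov's convex integration.

A symmetric derivative alone does not give Theorem B, because its trace has mean zero. The additional ingredient is a quadratic averaging effect, as in Kapitza's pendulum. Divergence-free oscillations exert a net force on geodesics without changing the mean curvature of the spheres. We cancel this force by a term that does change the mean curvature.

## 2. Barriers produce kernels: proof of Theorem C

Write $I=I_1$, and let $T$ bound the lengths of geodesics. If $f\in C^\infty_c(\operatorname{int}M)$, then $If$ is smooth on $SM$. Indeed, after extending $M$ slightly, the integral can be taken locally in $v$ over a fixed interval. The function $If$ is even and invariant under the geodesic flow.

Choose a smooth $\rho\ge0$ with $\{\rho>0\}=U$ and $|\nabla\rho|\le1$. The *depth*
$$d(v)=\max\rho\circ\gamma_v$$
is continuous, even and flow invariant.

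For $p\in\partial U$, the barrier condition gives $\varphi\in C^\infty(M)$ with $|d\varphi|\ge2$ on the compact set $S_pM\cap\{d=0\}$. By compactness, $|d\varphi(v)|\ge1$ whenever $v$ is based near $p$ and $d(v)$ is small.

Cover $\partial U$ by finitely many such neighbourhoods. We obtain functions $\varphi_1,\dots,\varphi_J$, cutoffs $\chi_1,\dots,\chi_J$ with values in $[0,1]$, and constants $\delta,\tau>0$ such that:

1. $|d\varphi_j(v)|\ge1$ if $v$ is based in $\operatorname{supp}\chi_j$ and $d(v)\le\delta$;
2. if $0<\rho(x)\le\delta$, then some $\chi_j$ equals $1$ on the ball of radius $\tau$ about $x$;
3. the closure of $\{0<\rho\le\delta\}$ lies in $O$.

Extend the indices periodically modulo $J$. Choose $\psi\in C_c^\infty((1,2))$ with $\psi=1$ on $[5/4,7/4]$. Fix $k_0\ge4$ with $2^{1-k_0}<\delta/2$. Choose $\psi_*\in C_c^\infty((\delta/2,\delta))$ taking both signs. Define
$$f_k=\psi(2^k\rho)\,\chi_k\cos(4^k\varphi_k),\qquad f=\psi_*(\rho)+\sum_{k\ge k_0}\frac{f_k}{k!}.$$
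The summands have disjoint supports, and $\|f_k\|_{C^m}\le C_m4^{km}$. Hence $f\in C_c^\infty(O)$.

**Step 1: an upper bound.** For all $m$ and $N$,
$$\|If_k\|_{C^m(\{d<\delta\})}\le C_{m,N}2^{-kN}.\tag{2.1}$$
Indeed, a derivative of order $m$ is a sum of integrals
$$\int b(t)\,e^{\pm i4^k\varphi_k(\gamma_v(t))}\,dt,$$
where $b$ has compact support and $|b^{(l)}|\le C_{m,l}4^{km}2^{kl}$. By (1), $|(\varphi_k\circ\gamma_v)'|\ge1$ on $\operatorname{supp}b$. Each integration by parts therefore gains a factor $2^{-k}$.

**Step 2: a lower bound.** Put $D=J(\lfloor T/\tau\rfloor+1)$. We claim that if $k\ge k_0$ and $2^{-k}\le d(v)<\delta$, then for some $j\in(k,k+D]$,
$$f_j\circ\gamma_v\text{ takes both values }\pm1,\qquad I(f_j^2)(v)\ge c\,4^{-j}.\tag{2.2}$$

Start at a maximum of $\rho\circ\gamma_v$. For $i\ge k$, let $t_i$ be the first time from then on at which $\rho=2^{-i}$. One of the $D/J$ intervals $[t_{k+lJ},t_{k+(l+1)J}]$, $0\le l<D/J$, has length less than $\tau$. By (2), $\chi_j=1$ on the corresponding arc for some $j\in(k+lJ,k+(l+1)J]$.

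During $[t_{j-1},t_j]$, the function $2^j\rho$ passes from $2$ to $1$. So $\psi(2^j\rho)=1$ on a subinterval of length at least $2^{-j-1}$. There the phase $4^j\varphi_j$ is monotone and changes by at least $2^{j-1}>2\pi$. This proves the first assertion. The second follows from $|\nabla f_j|\le C4^j$.

In particular, **$f$ takes both signs on every geodesic with $d>0$**. For $d<\delta$ this follows from (2.2). For $d\ge\delta$ it follows from the choice of $\psi_*$.

**Step 3: the weight on shallow geodesics.** Regard $f$ as a function on $SM$, and define
$$h=\frac{f\cdot If}{I(f^2)}\ \text{ on }\{d>0\},\qquad h=0\ \text{ on }\{d=0\}.$$
We show that $h$ is smooth.

Suppose $2^{-k}\le d(v)<2^{1-k}$, with $k\ge k_0$. Near $v$, only the $f_j$ with $j\ge k$ contribute. Since $\sum_{j\ge k}4^{jm}k!/j!\le C_m4^{km}$, we have the following bounds at $v$:

* derivatives of order $m$ of $k!\,f$ and of $(k!)^2I(f^2)$ are $O(4^{km})$;
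* every derivative of $k!\,If$, including order zero, is $O(2^{-kN})$ for every $N$, by (2.1);
* by (2.2),
$$(k!)^2I(f^2)\ge c\Big(\frac{k!}{(k+D)!}\Big)^24^{-k-D}\ge c'8^{-k}.$$

By the quotient rule, $h$ and all its derivatives are $O(d^N)$ for every $N$. Hence $h$ is smooth on $SM$.

By construction $I_{1-h}f=0$. Fix $\delta_1>0$ such that $|h|<1/2$ on $\{d\le\delta_1\}$.

**Step 4: positivity everywhere.** Let $\Theta$ be smooth, zero on $(-\infty,0]$ and positive on $(0,\infty)$. Put
$$f^\pm=\Theta(\pm f),\qquad P_\pm=\pm I(ff^\pm),\qquad c_\pm=1+(If)^2\mp\tfrac12If>0.$$
By Step 2, $P_\pm>0$ on $\{d>0\}$. On this set the weight
$$w_1=1+c_+f^+/P_++c_-f^-/P_-$$
is smooth and positive, and $I_{w_1}f=If+c_+-c_-=0$.

The function $I(\Theta(\rho-\delta_1/2))$ vanishes on $\{d\le\delta_1/2\}$ and has a positive lower bound on $\{d\ge\delta_1\}$. Composing it with a cutoff gives a smooth, even, flow invariant $\beta:SM\to[0,1]$ that equals $0$ and $1$ on these two sets respectively. Then
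$$w=(1-\beta)(1-h)+\beta w_1$$
has all the required properties. ∎

## 3. A model equation

Fix $B\in C_c^\infty((-1,1))$ with $B(X)=X-X^2/2$ near $0$. Fix $c\in\{0,1\}$. Call $\omega\in C^1(\mathbb R)$ **$\varepsilon$-balanced** if
$$\Big|\int_E\omega\Big|\le\varepsilon,\qquad\Big|\int_E(\omega^2-c)\Big|\le\varepsilon$$
for every interval $E$ of length at most $1$. Consider
$$X''=F(X,s):=1+B'(X)\omega'(s)+cB'(X)B''(X).\tag{3.1}$$
Solutions exist for all $s$. Since $X''=1$ where $|X|\ge1$, a solution that leaves $\{X\le1\}$ never returns.

**Lemma 1.** There is $\varepsilon>0$ with the following property. If $\omega$ is $\varepsilon$-balanced and $X$ solves (3.1) with $|X(0)|\le1$, then $J=\{s:X(s)\le1\}$ is a compact interval, and
$$Q(\xi):=\int_J\big(\xi'^2+\partial_XF(X(s),s)\,\xi^2\big)\,ds>0$$
for every nonzero $\xi\in H_0^1(J)$.

*Proof.* Suppose there is a sequence of counterexamples with $\varepsilon\to0$. Put $q=\omega^2-c$ and $P=X'-B'(X)\omega$. Then (3.1) becomes
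$$X'=P+B'\omega,\qquad P'=1-B''P\omega-B'B''q.\tag{3.2}$$
For intervals with $|E|\le1$, we have
$$\int_E(|\omega|+\omega^2+|q|)\le C(|E|+\varepsilon).\tag{3.3}$$
Integration by parts gives the following fact.

$(*)$ If functions $G$ are uniformly bounded, with uniformly bounded variation, on a fixed compact interval, then the integrals of $\omega G$ and $qG$ over its subintervals tend to zero uniformly.

After passing to a subsequence, there are two cases.

*Case 1: $(X(0),P(0))$ converges.* By (3.3) and Gronwall's inequality, $X$ and $P$ are uniformly bounded, with uniformly bounded variation, on compact intervals. By $(*)$, they converge locally uniformly to a solution of $X'=P$, $P'=1$. Thus the intervals $J$ eventually lie in a fixed compact interval.

The linearisation of (3.2) is
$$\xi'=\pi+B''\omega\xi,\qquad \pi'=-\omega(B'''P\xi+B''\pi)-q(B'B'')'\xi .$$
Solve it with $(\xi,\pi)=(0,1)$ at the left endpoint of $J$. Gronwall's inequality and $(*)$ give $\pi\to1$ uniformly on $J$. So $\xi\exp(-\int B''\omega)$ is eventually strictly increasing.

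We have found a solution of $\xi''=\partial_XF\,\xi$ whose only zero in $J$ is the left endpoint. By Jacobi's criterion $Q$ is positive definite, a contradiction.

*Case 2: $p=|P(0)|\to\infty$.* The substitution $s\mapsto-s$, $\omega(s)\mapsto-\omega(-s)$ lets us assume $P(0)<0$. By (3.2) and (3.3), for $|s|\le3/p$,
$$P=-(1+o(1))p,\qquad X(s)=X(0)-ps+o(1).$$
So the solution passes from $X>1$ to $X<-1$ during this time. It then follows a parabola and returns to $X=-1$ with $P=(1+o(1))p$. By the same estimates it reaches $X>1$ within a further time $3/p$.

Hence $J$ is compact, and $|X|\le1$ only in two intervals at the ends of $J$, each of length at most $6/p$. On these intervals $|P|=O(p)$, and any $\xi\in H^1_0(J)$ satisfies $\xi^2\le(6/p)\int_J\xi'^2$.

Integrating the term containing $\omega'$ by parts gives
$$Q(\xi)=\int_J\Big(\xi'^2-2B''\omega\xi\xi'+\big[c(B'B'')'-B'''\omega P-B'B'''\omega^2\big]\xi^2\Big).$$
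All terms but the first are supported in the two end intervals. By (3.3) and Cauchy–Schwarz, $Q(\xi)\ge(1-o(1))\int_J\xi'^2$. This is again a contradiction. ∎

## 4. Simple metrics with an oscillating shell

Fix $\varepsilon$ as in Lemma 1. Let $\Sigma\subset\mathbb R^n$ be the unit sphere, with its round metric $\sigma$.

Call a smooth map $W:\Sigma\times\mathbb R^n\to\mathbb R^n$ **admissible** if it and each of its derivatives are bounded, and
$$\omega(s)=\langle W(y,z+su),u\rangle\tag{4.1}$$
is $\varepsilon$-balanced for all $y\in\Sigma$, $z\in\mathbb R^n$ and unit $u\in T_y\Sigma$.

Define symmetric endomorphisms $A$ and $H$ of $T_y\Sigma$ by
$$\langle A(y,z)u,u\rangle=\langle D_zW(y,z)u,u\rangle,\qquad H(y,X,z)=B(X)A(y,z)+\tfrac c2B'(X)^2\,\mathrm{Id}.$$
With $\omega$ as in (4.1), we have
$$1+\langle\partial_XH(y,X,z+su)u,u\rangle=F(X,s).\tag{4.2}$$

Use polar coordinates $(r,y)$, and put $x=r-1$. For small $\eta>0$, let $\Lambda=\eta^{-1/8}$. Choose a smooth convex function $a(r)$ with $a=r$ for $x\le\eta$ and $a'=1+\Lambda$ for $x\ge\eta+\eta^2$. Define a complete metric on $\mathbb R^n$ by
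$$g_\eta=dr^2+\sigma_r,\qquad \sigma_r=a(r)^2\,\sigma\big(e^{2\eta H(y,\;x/\eta,\;y/\sqrt\eta)}\,\cdot\,,\cdot\big).\tag{4.3}$$
It is Euclidean for $x\le-\eta$.

**Proposition 2.** If $W$ is admissible, then $M=\{r\le2\}$ is simple for $g_\eta$ when $\eta$ is sufficiently small.

*Proof.* Constants below may depend on $W$ and on the sequence chosen in Step 2, but not on $\eta$. Define the shell and the collar by
$$L=\{|x|\le\eta\},\qquad K=\{\eta\le x\le\eta+\eta^2\}.$$

**Step 1: curvature.** Outside $\operatorname{int}L$ the metric is a warped product. Its curvature operator has eigenvalues $-a''/a$ and $(1-a'^2)/a^2$, both nonpositive. Also $\operatorname{Hess}(r^2/2)\ge g_\eta$ there, because $ra'\ge a$. Consequently:

* $\partial M$ is strictly convex;
* geodesic arcs in $M\setminus\operatorname{int}L$ have length at most $4$;
* a geodesic that leaves $\{x\le\eta\}$ never returns.

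Write a unit tangent vector as $\dot\gamma=\dot x\,\partial_r+u$, and another vector as $Y=\xi\,\partial_r+Z$, with $u$ and $Z$ tangent to the sphere. Then
$$Y\wedge\dot\gamma=\partial_r\wedge V+Z\wedge u,$$
where
$$V=\xi u-\dot xZ=\langle Y,\partial_r\rangle\dot\gamma-\langle\dot\gamma,\partial_r\rangle Y.$$
Put $\mathcal R=\langle R(Y,\dot\gamma)\dot\gamma,Y\rangle$. Outside $\operatorname{int}L$,
$$\mathcal R\le-(a''/a)|V|^2.\tag{4.4}$$

In $L$, use a fixed finite atlas on $\Sigma$. The first derivatives of $\sigma_r$ are bounded, and
$$\partial_y^2\sigma_r=O(1),\qquad\partial_r\partial_y\sigma_r=O(\eta^{-1/2}),\qquad\tfrac12\partial_r^2\sigma_r=\eta^{-1}\sigma(\partial_X^2H\,\cdot,\cdot)+O(1).$$
These are the only second derivatives that occur in the curvature components with zero, one and two radial indices, respectively. Therefore, in $L$,
$$\mathcal R=-\eta^{-1}\sigma(\partial_X^2H\,V,V)+O\big(\eta^{-1/2}|V||Y|+|Y|^2\big).\tag{4.5}$$

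**Step 2: limits of geodesics.** Suppose the proposition fails. Then along a sequence $\eta\to0$ there are unit speed geodesics $\gamma$ that are trapped in $M$ or have conjugate points in $M$. By Step 1 they meet $L$. Arrange that $\gamma(0)\in L$, and set
$$\theta=\max\{|\dot x(0)|,\sqrt\eta\}.$$
The radial equation is $\ddot x=\frac12\partial_r\sigma_r(u,u)$. Its right side is bounded on $\{-1/2\le x\le\eta\}$. After passing to a subsequence, one of two cases holds.

*Steep case: $\theta/\sqrt\eta\to\infty$.* In time $O(\eta/\theta)$ within $L$, the radial velocity changes by $o(\theta)$. So $\gamma$ crosses $L$ monotonically, with $|\dot x|=(1+o(1))\theta$. A Euclidean chord of the inner ball has the same $|\dot x|$ at both ends. Hence $\gamma$ crosses $L$ exactly twice, each time in time $O(\eta/\theta)$.

*Grazing case: $\theta=O(\sqrt\eta)$.* Put
$$X_\eta(s)=x(\sqrt\eta\,s)/\eta,\qquad J_\eta=\{s:X_\eta(s)\le1\}.$$
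The set $J_\eta$ is an interval containing $0$. On $J_\eta\cap[-S,S]$, for any fixed $S$, both $X_\eta$ and $X_\eta'$ are bounded. The Christoffel symbols are bounded along this arc. Hence, with $u_0=u(0)/|u(0)|_\sigma$,
$$u=u_0+o(1),\qquad \frac{y(\sqrt\eta\,s)}{\sqrt\eta}=\frac{y(0)}{\sqrt\eta}+su_0+o(1).$$

Let $\omega_\eta$ be the function (4.1) for the data $(y(0),\,y(0)/\sqrt\eta,\,u_0)$. By Arzelà–Ascoli, we may assume that $\omega_\eta$ converges in $C^1_{\rm loc}$ to an $\varepsilon$-balanced $\omega$. We may also assume that $(X_\eta(0),X_\eta'(0))$ converges.

Let $X$ solve (3.1) with these limiting data. By (4.2) and Gronwall's inequality, uniformly on $J_\eta\cap[-S,S]$,
$$X_\eta-X\to0,\qquad \sigma(\partial_X^2H\,u,u)-\partial_XF(X(s),s)\to0.\tag{4.6}$$
By Lemma 1 we can choose $S$ with $X(\pm S)>1$. Then eventually $J_\eta\subset(-S,S)$. We may assume that $J_\eta$ converges to an interval $J_0\subset\{X\le1\}$.

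*Consequences in both cases.* The part of $\gamma$ in $\{x\le\eta\}$ is a compact arc of length at most $3$, with $|\dot x|=O(\theta)$ at its ends. So $\gamma\cap M$ has length at most $11$. In particular $\gamma$ is not trapped, and it must have conjugate points.

The geodesic crosses $K$ during two time intervals $T_-$ and $T_+$. In $K$,
$$\ddot x=(a'/a)(1-\dot x^2),\qquad \tfrac12\le a'/a\le1+\Lambda.$$
Since $K$ has width $\eta^2$, it follows that $|T_\pm|=O(\eta)$ and that $\dot x^2=O(\theta^2+\Lambda\eta^2)=O(\theta^2)$ on $T_\pm$. As $\int a''dr=\Lambda$, there is $c_0>0$ with
$$\int_{T_\pm}\frac{a''}{a}\,dt\ge\frac{c_0\Lambda}{\theta}.\tag{4.7}$$

**Step 3: normalisation.** Take a nonzero Jacobi field $Y$ between two conjugate points, vanishing at both, and extend it by zero. Normalise it so that
$$\int|\nabla_tY|^2dt=\int\mathcal R\,dt=1.$$
The length bound gives $|Y|\le4$.

The times at which $\gamma\in L\cup K$ are covered by one or two intervals of length $O(\eta/\theta)$, each containing $T_-$ or $T_+$. On these intervals $|\nabla\partial_r|=O(\Lambda)$, so
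$$|\nabla_tV|\le2|\nabla_tY|+O(\Lambda).$$
Since $\Lambda^2\sqrt\eta\to0$, the integral of $|\nabla_tV|^2$ over them is bounded.

Put
$$m_\pm=\min_{T_\pm}|V|,\qquad\mu=(m_-^2+m_+^2)/\theta.$$
By Cauchy–Schwarz, $|V|^2=O(\theta\mu+\eta/\theta)$ on the covering intervals. Hence
$$\eta^{-1}\int_{\gamma\in L}|V|^2dt=O(\mu+\eta/\theta^2).\tag{4.8}$$

Now combine (4.4), (4.5) and (4.7), using $\eta^{-1/2}|V|\le\eta^{-3/4}|V|^2+\eta^{-1/4}$. We obtain
$$1+c_0\Lambda\mu\le-\eta^{-1}\int_{\gamma\in L}\sigma(\partial_X^2H\,V,V)\,dt+C\eta^{-3/4}\int_{\gamma\in L}|V|^2dt+o(1).\tag{4.9}$$
By (4.8), the right side is $O(\mu+\eta/\theta^2)+o(1)$. Since $\Lambda\to\infty$ and $\eta/\theta^2\le1$, this forces $\mu\to0$.

In the steep case the right side of (4.9) now tends to zero, a contradiction.

**Step 4: the weak limit.** In the grazing case, define on $J_\eta$
$$\hat V(s)=\eta^{-1/4}V(\sqrt\eta\,s),\qquad\hat\xi(s)=\eta^{-1/4}\xi(\sqrt\eta\,s).$$
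By Step 3, $\hat V$ is bounded. At the endpoints of $J_\eta$, since $|T_\pm|=O(\eta)$,
$$|\hat V|\le\eta^{-1/4}\big(m_\pm+O(\sqrt\eta)\big)\to0.$$
Because $\dot x=O(\sqrt\eta)$, we have $\hat V=\hat\xi u+o(1)$. So $\hat\xi$ is also bounded and tends to zero at the endpoints. Moreover $|\dot\xi|\le|\nabla_tY|+C$ along this arc, which gives
$$\int_{J_\eta}\hat\xi'^2ds\le1+o(1).$$

Extend $\hat\xi$ by constants to $[-S,S]$. A subsequence converges uniformly, and weakly in $H^1$, to a function $\xi_0$. This function vanishes outside $J_0$ and satisfies $\int\xi_0'^2\le1$.

By (4.6) and (4.8), passing to the limit in (4.9) gives
$$1\le-\int_{J_0}\partial_XF(X(s),s)\,\xi_0^2\,ds.$$
Thus $\xi_0\ne0$ and $Q(\xi_0)\le0$, contradicting Lemma 1. ∎

## 5. Proof of Theorem A

We need a hypersphere with $n-2$ negative principal curvatures at each point. As noted above, such examples are indicated in [A]. We give a full derivation from Proposition 2.

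**Lemma 3.** There is a smooth periodic $W_0:\mathbb R^n\to\mathbb R^n$ such that $\operatorname{sym}DW_0$ has at least $n-1$ negative eigenvalues at every point.

*Proof.* We first construct symmetric $j\times j$ matrices $G_j$, depending smoothly on $(s_2,\dots,s_j)\in[-1,1]^{j-1}$. Each will have top left entry $0$ and $j-1$ negative eigenvalues. Start with $G_1=(0)$.

Given $G_{j-1}$, its largest eigenvalue $\nu$ is nonnegative, and hence simple. Since the cube is contractible, there is a smooth unit eigenvector $e_{j-1}$ for $\nu$. Choose a constant $K_j$ with $K_j^2>2\max\nu$, and set
$$G_j=\begin{pmatrix}G_{j-1}&K_js_je_{j-1}\\K_js_je_{j-1}^T&2s_j^2-1\end{pmatrix}.$$
This is the orthogonal sum of a negative definite block of size $j-2$ and
$$\begin{pmatrix}\nu&K_js_j\\K_js_j&2s_j^2-1\end{pmatrix}.$$
The last block has a negative diagonal entry if $s_j^2<1/2$, and negative determinant otherwise. This completes the induction.

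Let $E_1,\dots,E_n$ be the standard basis, and regard $e_{j-1}$ as a vector in $\mathbb R^n$. For positive integers $N_j$, substitute $s_j=\sin(N_jz_j)$ and put
$$W_0(z)=-\sum_{j=2}^n\frac1{N_j}\Big(2K_j\cos(N_jz_j)\,e_{j-1}+\tfrac12\sin(2N_jz_j)\,E_j\Big).$$
The $z_j$-derivative of the $j$-th term is $2K_js_je_{j-1}+(2s_j^2-1)E_j$. Its other first derivatives are $O(\sum_{2\le i<j}N_i/N_j)$. So if $N_2\ll\dots\ll N_n$, then $\operatorname{sym}DW_0$ is uniformly as close to $G_n$ as we wish. ∎

Multiply $W_0$ by a large constant, so that $\mathrm{Id}+\operatorname{sym}DW_0$ also has at least $n-1$ negative eigenvalues everywhere. Take $c=0$ and
$$W(y,z)=\lambda^{-1}W_0(\lambda z).$$
This is admissible for large $\lambda$, because $|W|=O(\lambda^{-1})$. Proposition 2 gives a simple metric $g_\eta$.

Since $B(0)=0$ and $B'(0)=1$, the sphere $\{r=1\}$ has second fundamental form
$$\mathrm{II}=\tfrac12\partial_r\sigma_r=\sigma\big((\mathrm{Id}+A)\,\cdot,\cdot\big).$$
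At each point this is the restriction of a value of $\mathrm{Id}+\operatorname{sym}DW_0$ to a hyperplane. So at each $p$ in the sphere, $\mathrm{II}$ is negative definite on some $(n-2)$-dimensional subspace $E_p$.

This condition is open in the metric, and so is simplicity (see [PSU]). Let $g$ be any metric near $g_\eta$ with both properties.

Then $U=\{r<1\}$ is a barrier. Indeed, let $p\in\partial U$ and $v\in S_pM$. If $\gamma_v$ misses $U$, then $v$ is tangent to $\partial U$ and $\mathrm{II}(v,v)\ge0$. Hence $v$ does not lie in the hyperplane $E_p\oplus\mathbb R\partial_r$.

The same holds for $\{r<r_i\}$, where $r_1,\dots,r_N$ are distinct radii close to $1$. Apply Theorem C in disjoint neighbourhoods of these $N$ spheres to obtain pairs $(f_i,w_i)$. The weight $w=\prod_iw_i$ equals $w_i$ over $\operatorname{supp}f_i$. Thus $I_wf_i=0$ for every $i$. ∎

## 6. Proof of Theorem B

Now take $c=1$.

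**Lemma 4.** If $n\ge3$, there is an admissible $W$ with $\operatorname{tr}A\equiv0$.

*Proof.* For $\alpha<\beta$, consider the skew-symmetric matrix given by $R_{\alpha\beta}y=y_\alpha E_\beta-y_\beta E_\alpha$. For orthonormal $y,u$,
$$\sum_{\alpha<\beta}\langle R_{\alpha\beta}y,u\rangle^2=1.$$
List each of these matrices $N$ times, as $R_1,\dots,R_m$. Since $n\ge3$, we can choose nonzero vectors $k_j\in\ker R_j$.

Perturb the $k_j$ so that all their coordinates are algebraically independent over $\mathbb Q$. Replace $R_j$ by $\Pi_jR_j\Pi_j$, where $\Pi_j$ is the orthogonal projection onto the new $k_j^\perp$. The $R_j$ remain skew-symmetric, and for a small enough perturbation,
$$R_jk_j=0,\qquad\|R_j\|\le1,\qquad\Big|\frac1N\sum_j\langle R_jy,u\rangle^2-1\Big|\le\frac1N$$
for all orthonormal $y,u$. Define
$$W(y,z)=\sqrt{2/N}\sum_j\cos(\lambda k_j\cdot z)\,R_jy.$$

Since $R_jy\in T_y\Sigma$, the $j$-th term contributes to $\operatorname{tr}A$ a multiple of $k_j\cdot R_jy=-R_jk_j\cdot y=0$. So $\operatorname{tr}A=0$.

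It remains to check that the functions (4.1) are balanced. Let $\mathcal K$ be the list of the vectors $k_i$ and $k_i\pm k_j$ with $i<j$. We claim that a hyperplane through the origin contains at most $3^{n-1}$ of them.

By algebraic independence, any $n$ integer combinations of the $k_j$ with linearly independent coefficient vectors are linearly independent in $\mathbb R^n$. So the coefficient vectors of the members of $\mathcal K$ in a hyperplane span a subspace of $\mathbb R^m$ of dimension at most $n-1$. The elements of such a subspace are determined by some $n-1$ coordinates. It therefore contains at most $3^{n-1}$ vectors with entries in $\{0,\pm1\}$, which proves the claim.

By compactness of the unit sphere, there is $\kappa>0$ such that, for every unit $u$, at most $3^{n-1}$ members $k\in\mathcal K$ satisfy $|k\cdot u|<\kappa$.

Write $b_j=\langle R_jy,u\rangle$ and $\phi_j=\lambda k_j\cdot(z+su)$. Then $|b_j|\le1$, and
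$$\omega=\sqrt{2/N}\sum_jb_j\cos\phi_j,$$
$$\omega^2=\frac1N\sum_jb_j^2(1+\cos2\phi_j)+\frac2N\sum_{i<j}b_ib_j\big(\cos(\phi_i-\phi_j)+\cos(\phi_i+\phi_j)\big).$$
In each formula, all but at most $3^{n-1}$ of the cosines have integral of modulus at most $2/(\lambda\kappa)$ over every interval. Hence, for $|E|\le1$ and uniformly in $y,z,u$,
$$\Big|\int_E\omega\Big|\le3^{n-1}\sqrt{2/N}+\frac{C_N}\lambda,\qquad\Big|\int_E(\omega^2-1)\Big|\le\frac{1+2\cdot3^{n-1}}N+\frac{C_N}\lambda .$$
Choose first $N$ large, and then $\lambda$ large. ∎

With this $W$, Proposition 2 gives a simple metric $g_\eta$ with $\eta<1$. For $x\le\eta$, the area density of $\sigma_r$ relative to $\sigma$ is
$$r^{n-1}e^{\eta\operatorname{tr}H}=r^{n-1}\exp\Big(\frac{(n-1)\eta}2B'(x/\eta)^2\Big).$$
So each of these coordinate spheres has constant mean curvature
$$\mathfrak h(r)=(n-1)\Big(\frac1r+(B'B'')(x/\eta)\Big).$$
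Near $X=0$ we have $B'B''=X-1$. Therefore
$$\mathfrak h(1)=0,\qquad\mathfrak h'(1)=(n-1)(\eta^{-1}-1)>0.$$
In particular $\{r=1\}$ is minimal.

For parallel hypersurfaces, $\mathfrak h'=-|\mathrm{II}|^2-\operatorname{Ric}(\partial_r,\partial_r)$. The second variation of area of $\{r=1\}$ in the direction $\phi\,\partial_r$ is therefore
$$\int\big(|\nabla\phi|^2+\mathfrak h'(1)\,\phi^2\big),$$
which is positive for $\phi\not\equiv0$. So the sphere is strictly stable. ∎
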